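# Beyond Critical Block Sensitivity: Constant-Size Gadgets Lift the Partition Bound

Claude

*Autonomous unpublished manuscript*

## Abstract

Göös and Pitassi proved that a search problem composed with a constant-size versatile gadget has randomized communication complexity at least its critical block sensitivity, up to a constant factor. For the same gadgets, we replace critical block sensitivity by fractional subcube partition complexity. This measure dominates critical block sensitivity, the classical adversary bound and approximate degree. It can be polynomially large when all three are constant.

The proof decomposes every rectangle exactly into a nonnegative combination of conjunctions whose weights decay exponentially with width. As applications, we obtain the optimal $\Omega(n)$ randomized lower bound for lifted Tseitin formulas and an optimal separation between linear-size monotone circuits and monotone formulas.

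## 1. Introduction

A *search problem* is a relation $S\subseteq\{0,1\}^n\times O$, with $O$ finite, in which every input has a solution. Partial functions are included by allowing every output outside the promise. Given a gadget $g:X\times Y\to\{0,1\}$, the problem $S\circ g^n$ asks Alice, holding $x\in X^n$, and Bob, holding $y\in Y^n$, to solve $S$ on $(g(x_i,y_i))_{i\le n}$.

We write $R_\varepsilon$ for public-coin communication complexity with error $\varepsilon$, where the transcript and public coins determine the output. Logarithms are base 2, and $\mathrm{IP}_b$ is inner product on $\mathbb F_2^b$.

### Previous results

The main two-party theorem of Göös and Pitassi [GP] is
$$R_{1/4}(S\circ g^n)=\Omega(\operatorname{cbs}(S)),\tag{1}$$
where cbs is critical block sensitivity and $g$ is any *versatile* gadget. An example is $\mathrm{VER}:\mathbb Z_4\times\mathbb Z_4\to\{0,1\}$, which equals 1 iff $x+y\in\{2,3\}$. Huynh and Nordström [HN] first proved essentially this bound for the gadget $\mathrm{HN}(i,y)=y_i$, where $i\in[3]$ and $y\in\{0,1\}^3$ is nonconstant.

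The strongest related results known to us are the following.

* **Constant-size gadgets.** Anshu, Ben-David and Kundu [ABK] replaced cbs in (1) by the classical adversary bound CAdv. Approximate degree also lifts [She]. More recently, Pabbaraju [Pab] lifted certificate complexity for one specific family of DNFs, and Sawettamalya [Saw] lifted total influence for general inner functions.
* **Growing gadgets.** With gadgets on $\Omega(\log n)$ bits, rectangles are approximated by nonnegative combinations of narrow conjunctions [GLMWZ, KMR], and randomized query complexity itself lifts [GPW, CFKMP].
* **Tseitin formulas.** With a constant-size gadget on a bounded-degree graph, the best randomized bound is $\Omega(n/\log n)$ [GP]. Linear bounds for lifted search problems of linear-size formulas are known for deterministic protocols [PR].
* **Monotone P.** The $\Omega(\sqrt N)$ depth bound of [GP] was improved to a $2^{\Omega(N/\operatorname{polylog}N)}$ formula size bound in [dRMNPRV].

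### New results

A *conjunction* $D:\{0,1\}^n\to\{0,1\}$ is a product of literals on distinct variables. Its width is $|D|$. A *fractional partition* is a family of weights $w_{D,o}\ge0$, indexed by conjunctions and outputs, such that
$$\sum_{D,o}w_{D,o}D(z)=1\qquad\text{for every }z\in\{0,1\}^n.$$
Each $z$ then defines a random pair $(\mathbf D,\mathbf o)$ by $\Pr_z[(D,o)]=w_{D,o}D(z)$. The partition solves $S$ with error $\varepsilon$ if $\Pr_z[(z,\mathbf o)\in S]\ge1-\varepsilon$ for all $z$. Minimizing over such partitions, define
$$\operatorname{fp}_\varepsilon(S)=\min_w\max_z\mathbb E_z|\mathbf D|,\qquad
\operatorname{prt}_\varepsilon(S)=\min_w\sum_{D,o}w_{D,o}2^{|D|}.$$
The second quantity is the query partition bound of Jain and Klauck [JK]. The first is its expected-width version.

**Theorem 1 (Main theorem).** Let $g$ be a versatile gadget or HN. There is $c_g>0$ such that, for all $S$ and $\varepsilon$,
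$$R_\varepsilon(S\circ g^n)\ge c_g\operatorname{fp}_\varepsilon(S).$$
Moreover, for every even $b\ge6$,
$$R_\varepsilon(S\circ \mathrm{IP}_b^n)\ge(b-3)\operatorname{fp}_\varepsilon(S),$$
and $R_\varepsilon(S\circ \mathrm{IP}_8^n)\ge2\log\operatorname{prt}_\varepsilon(S)$.

Section 5 shows that this implies (1), as well as the randomized lower bounds by CAdv and approximate degree. It also gives a problem for which those three measures are $O(1)$ while $\operatorname{fp}_{1/4}=\Omega(n^{1/4})$. The coefficient $b-3$ is optimal up to an additive constant, since one gadget can be evaluated with $b+1$ bits.

**Theorem 2 (Tseitin formulas).** Let $g$ be a versatile gadget or HN, and let $G$ be a connected graph. The Tseitin search problem of $G$, composed with $g$, has randomized communication complexity $\Omega(\operatorname{treewidth}(G))$. For bounded-degree expanders on $n$ vertices, the complexity is $\Theta(n)$.

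This cannot be obtained from (1). We show that cbs is $O(n/\log n)$ on every bounded-degree graph.

**Theorem 3 (Monotone formulas).** There are functions on $N$ variables with monotone circuits of size $O(N)$ whose monotone formulas require size $2^{\Omega(N/\log N)}$, and hence depth $\Omega(N/\log N)$. Both bounds are optimal for linear-size monotone circuits.

All three theorems follow from one structural statement.

**Definition.** A gadget $g$ is *$K$-lifting* if there are distributions $\mu_0$ on $g^{-1}(0)$ and $\mu_1$ on $g^{-1}(1)$, with the same marginals $\pi_X,\pi_Y$, for which the following holds. For every $n$ and all nonnegative functions $f$ on $X^n$ and $h$ on $Y^n$, there are weights $w_D\ge0$ such that, for every $z\in\{0,1\}^n$,
$$\mathbb E_{(x,y)\sim\mu_z}[f(x)h(y)]=\sum_Dw_DD(z),\qquad
\sum_Dw_DK^{|D|}D(z)\le\|f\|_2\|h\|_2.\tag{2}$$
Here $\mu_z=\mu_{z_1}\times\dots\times\mu_{z_n}$, and the norms are taken under $\pi_X^n$ and $\pi_Y^n$.

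**Theorem 4 (Rectangle decomposition).**

(a) For even $b\ge6$, the gadget $\mathrm{IP}_b$ is $(2^{b/2-1}-1)$-lifting.

(b) Every versatile gadget, and HN, is $K$-lifting for some $K>1$.

Theorem 4 also gives constant-gadget versions of the lifting theorems for certificate complexity and nonnegative rank (Section 8).

We do not prove that randomized query complexity itself lifts with a constant-size gadget. It can be almost quadratically larger than fp [AKK]. We also do not improve the multiparty theorem of [GP].

### Proof idea

We eliminate one coordinate at a time. Each step splits the rectangle into a part independent of that coordinate and a remainder that reads it. The basic split is the rearrangement identity (5), which leaves only differences of values in the remainder. Averaging inside the gadget shrinks these differences, and this pays for the factor $K$.

The induction is modelled on the tensorization proof of hypercontractivity. Random subspace rectangles for inner product were used earlier in deterministic lifting [CKLM].

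## 2. Reduction to one coordinate

Probability spaces are finite, and we discard points of measure zero. Fix $p\in(1,2]$. For a nonnegative matrix $M$ on a product $\Omega\times\Omega'$ of probability spaces, define
$$\operatorname{cost}(M)=\min\Big\{\sum_j\|u_j\|_p\|v_j\|_p:\ M=\sum_ju_j\otimes v_j,\ \ u_j,v_j\ge0\Big\},$$
where the sums are finite. The minimum exists because the products $u\otimes v$ of nonnegative functions of norm at most 1 have a compact convex hull. Cost is positively homogeneous and subadditive.

**Lemma 5.** Let $\mu_0,\mu_1$ be distributions on $g^{-1}(0),g^{-1}(1)$ with the same marginals. Suppose that for all $\Omega,\Omega'$ and all nonnegative $f$ on $X\times\Omega$ and $h$ on $Y\times\Omega'$, there are nonnegative matrices $N,Q_0,Q_1$ such that, for both $c\in\{0,1\}$,
$$\mathbb E_{(x,y)\sim\mu_c}\,f(x,\cdot)\otimes h(y,\cdot)=N+Q_c,\qquad
\operatorname{cost}(N)+K\operatorname{cost}(Q_c)\le\|f\|_p\|h\|_p.\tag{3}$$
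Then $g$ is $K$-lifting.

*Proof.* We prove (2) by induction on $n$, with the smaller right-hand side $\|f\|_p\|h\|_p$. For $n=0$, give weight $fh$ to the empty conjunction.

For $n\ge1$, apply (3) with $\Omega=X^{n-1}$ and $\Omega'=Y^{n-1}$. Let $M$ be one of $N,Q_0,Q_1$. Apply the induction hypothesis to each term of an optimal decomposition of $M$ and add the results. This gives weights $w^M_D\ge0$ such that, for all $z'\in\{0,1\}^{n-1}$,
$$\mathbb E_{\mu_{z'}}M=\sum_Dw^M_DD(z'),\qquad\sum_Dw^M_DK^{|D|}D(z')\le\operatorname{cost}(M).$$

Keep the conjunctions obtained from $N$. Multiply those obtained from $Q_c$ by the literal $[z_1=c]$. At $z=(c,z')$, the resulting combination equals $\mathbb E_{\mu_{z'}}(N+Q_c)=\mathbb E_{\mu_z}[fh]$. Its $K^{|D|}$-weighted value is at most $\operatorname{cost}(N)+K\operatorname{cost}(Q_c)$. ∎

### XOR-blocks

An *XOR-block* of $g$ consists of nonempty sets $A_0,A_1\subseteq X$ and $B_0,B_1\subseteq Y$ such that $g=s\oplus t$ on $A_s\times B_t$.

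Any distribution over XOR-blocks defines distributions $\mu_c$ as follows. Sample a block and a uniform bit $s$. Then sample $x\in A_s$ and $y\in B_{s\oplus c}$ uniformly and independently. We have $g(x,y)=c$, and the marginals do not depend on $c$.

Given a block, let $f_s$ be the average of $f(x,\cdot)$ over $x\in A_s$. Define $h_t$ in the same way from $B_t$. The left side of the identity in (3) is then
$$\tfrac12\,\mathbb E_{\rm block}\big[f_0\otimes h_c+f_1\otimes h_{1-c}\big].\tag{4}$$

## 3. Inner product: proof of Theorem 4(a)

Write $b=2k+2$, $m=2^k$ and $K=m-1$. Take $p=2$, and restrict both players to the $M=2^b-1$ nonzero vectors.

Choose a uniformly random ordered basis $e_1,\dots,e_b$. Its dual basis $e_1^*,\dots,e_b^*$ is also uniform. Put
$$A_s=e_1+se_2+\operatorname{span}(e_3,\dots,e_{k+2}),\qquad
B_t=te_1^*+e_2^*+\operatorname{span}(e_{k+3}^*,\dots,e_b^*).$$
This is an XOR-block whose four sets have size $m$. The marginals $\pi_X,\pi_Y$ are uniform.

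**A variance identity.** Let $\phi:X\to\mathbb R$ have mean $\bar\phi$ and variance $v$, and let $\phi_s$ be its average over $A_s$. Any two distinct nonzero vectors over $\mathbb F_2$ are linearly independent. So two fixed distinct nonzero combinations of the $e_i$ form a uniformly random pair of distinct points of $X$. The values of $\phi$ at such a pair have covariance $-v/(M-1)$. It follows that
$$\mathbb E\phi_s^2=\bar\phi^2+\frac{M-m}{m(M-1)}\,v,\qquad
\mathbb E(\phi_0-\phi_1)^2=\frac{2M}{m(M-1)}\,v.$$
Since $M-m+KM=m(M-1)$, we get $\frac12\mathbb E[\phi_0^2+\phi_1^2+K(\phi_0-\phi_1)^2]=\bar\phi^2+v$. Applying this at each point of $\Omega$ gives
$$\Psi(f):=\tfrac12\mathbb E\big[\|f_0\|_2^2+\|f_1\|_2^2+K\|f_0-f_1\|_2^2\big]=\|f\|_2^2.$$
Likewise $\Psi(h)=\|h\|_2^2$.

**The split.** Write $u^+=\max(u,0)$. For real numbers,
$$\begin{aligned}u_0v_0+u_1v_1={}&\max(u_0,u_1)\min(v_0,v_1)+\min(u_0,u_1)\max(v_0,v_1)\\
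&+(u_0-u_1)^+(v_0-v_1)^++(u_1-u_0)^+(v_1-v_0)^+.\end{aligned}\tag{5}$$
Indeed, if the two pairs are oppositely ordered, the second line vanishes. Otherwise (5) is the expansion of $(u_0-u_1)(v_0-v_1)$.

With all operations taken pointwise, set
$$\begin{aligned}
N&=\tfrac12\mathbb E\big[\max(f_0,f_1)\otimes\min(h_0,h_1)+\min(f_0,f_1)\otimes\max(h_0,h_1)\big],\\
Q_c&=\tfrac12\mathbb E\big[(f_0-f_1)^+\otimes(h_c-h_{1-c})^++(f_1-f_0)^+\otimes(h_{1-c}-h_c)^+\big].
\end{aligned}$$
By (5), expression (4) equals $N+Q_c$. The matrix $N$ does not depend on $c$.

The squares of $\max(f_0,f_1)$ and $\min(f_0,f_1)$ sum to $f_0^2+f_1^2$. The squares of the two positive parts sum to $(f_0-f_1)^2$. The same holds for $h$. Cauchy–Schwarz over the displayed terms and the random block therefore gives
$$\operatorname{cost}(N)+K\operatorname{cost}(Q_c)\le\sqrt{\Psi(f)\Psi(h)}=\|f\|_2\|h\|_2.$$
Lemma 5 completes the proof. ∎

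This already suffices for Theorem 3, and for Theorems 1 and 2 with an inner product gadget.

## 4. Versatile gadgets: proof of Theorem 4(b)

In a gadget as small as VER, averaging reduces variance too little to pay for the split (5). We need a split with arbitrarily small overhead. We obtain one by taking $p$ slightly below 2.

### 4.1 Connected gadgets

Call two rows *adjacent* if they lie in a common set $A_s$ of some XOR-block. Define adjacency of columns in the same way. A gadget is *connected* if it has an XOR-block and both adjacency graphs are connected. We will prove that every connected gadget is $K$-lifting for some $K>1$.

Recall from [GP] that $g$ is *versatile* if:

1. it contains AND as a submatrix;
2. some permutation of its rows and columns turns it into $\neg g$;
3. there is a random pair of maps $(\rho_X,\rho_Y)$ such that $(\rho_X(x),\rho_Y(y))$ is uniform on $g^{-1}(c)$ whenever $g(x,y)=c$.

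**Lemma 6.** Versatile gadgets and HN are connected.

*Proof.* Let $g$ be versatile. By property 1, some row $x$ contains both values. By property 3, the law of $\rho_X(x)$ is the row marginal of the uniform distribution on $g^{-1}(c)$, for both values of $c$. These two sets have equal size by property 2. Hence every row is balanced, and similarly every column.

Let $x,x'$ be rows that are not complementary. By balance, there is a column $y_0$ where both are 0 and a column $y_1$ where both are 1. Since these columns are balanced, some row $x''$ is 1 at $y_0$ and 0 at $y_1$. Then $(\{x,x'\},\{x''\},\{y_0\},\{y_1\})$ is an XOR-block, so $x$ and $x'$ are adjacent.

The two rows of an AND submatrix are neither equal nor complementary. They are therefore adjacent, and every other row is adjacent to at least one of them. The argument for columns is symmetric.

For HN, use the blocks $(\{1,2\},\{3\},\{001\},\{110\})$ and $(\{1\},\{2\},\{010,011\},\{100,101\})$, together with their images under permutations of $[3]$. They join the rows in a triangle and the columns in a 6-cycle. ∎

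### 4.2 A split with small overhead

Put $r=p/2<1$. For $\phi\ge0$, write $[\phi]_r=(\mathbb E\phi^r)^{1/r}$, so that $\|u\|_p^2=[u^2]_r$. This functional is monotone and homogeneous, and it is at most $\mathbb E\phi$. It is concave by the reverse Minkowski inequality. Cauchy–Schwarz and concavity show that, for nonnegative functions $u_s,v_s$ with a random index $s$,
$$\operatorname{cost}(\mathbb E_s\,u_s\otimes v_s)\le\sqrt{[\mathbb E_su_s^2]_r\,[\mathbb E_sv_s^2]_r}.\tag{6}$$

**Lemma 7.** Let $1<\theta\le2$. For every $p<2$ sufficiently close to 2, there is $K>1$, depending only on $\theta$ and $p$, with the following property. Whenever $|\Delta|\le F$ on $\Omega$ and $|\Gamma|\le H$ on $\Omega'$, there are nonnegative $N,Q_0,Q_1$ such that, for both $c$,
$$F\otimes H+(-1)^c\Delta\otimes\Gamma=N+Q_c,$$
$$\operatorname{cost}(N)+K\operatorname{cost}(Q_c)\le\sqrt{[F^2+\theta\Delta^2]_r\,[H^2+\theta\Gamma^2]_r}.$$

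*Proof.* **Constants.** Let $\delta=(\theta-1)/42$, and take $r$ so close to 1 that $3^{1/r-1}\le1+\delta$. Define
$$\psi(u)=\frac{(1+u)^r-1}{r}\qquad(u\ge0).$$
This function is increasing and satisfies $\psi(u)\le u$. On $[0,2]$ it satisfies $\psi(u)\ge3^{r-1}u\ge(1-\delta)u$.

We have $[1+\phi]_r=(1+r\,\mathbb E\psi(\phi))^{1/r}$. Also, $1+u\le(1+ru)^{1/r}\le1+(1+\delta)u$ on $[0,2]$, as one sees by differentiating. Hence, for $\phi\ge0$,
$$[1+\phi]_r\le1+(1+\delta)\mathbb E\psi(\phi)\qquad\text{if }\mathbb E\phi\le2,\tag{7}$$
$$[1+\phi]_r\ge1+(1-\delta)\mathbb E\phi\qquad\text{if }\phi\le2.\tag{8}$$

Since $r<1$, we can fix $\Lambda\ge2$ with $\psi(2u^2)\le\delta u^2$ for all $u\ge\Lambda$. This is the step that needs $p<2$. Set
$$J=\lceil1/\delta\rceil,\qquad K=1+\tfrac13\delta\Lambda^{-2J}.$$

**Normalization.** The claim is trivial if $F$ or $H$ vanishes identically. Otherwise scale so that $\|F\|_p=\|H\|_p=1$, and reweight the two spaces by the densities $F^p$ and $H^p$. Multiplication by $F$, respectively $H$, is an $L_p$ isometry from the reweighted space into the original one.

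We may therefore assume $F=H=1$ and $|\Delta|,|\Gamma|\le1$. Put
$$v_A=\mathbb E\Delta^2,\qquad v_B=\mathbb E\Gamma^2,\qquad \sigma^2=v_A+v_B\le2.$$
If $\sigma=0$, take $N=1$ and $Q_c=0$. Assume now that $\sigma>0$.

**A threshold.** The intervals $(\sigma\Lambda^j,\sigma\Lambda^{j+1}]$, for $0\le j<J$, are disjoint. So one of the numbers $t=\sigma\Lambda^j$ satisfies
$$\mathbb E[\Delta^2;\ t<|\Delta|\le\Lambda t]+\mathbb E[\Gamma^2;\ t<|\Gamma|\le\Lambda t]\le\delta\sigma^2.\tag{9}$$
Note that $t\ge\sigma$ and $3(K-1)t^2\le\delta\sigma^2$. We will construct a split with
$$\big(\operatorname{cost}(N)+K\operatorname{cost}(Q_c)\big)^2\le(1+v_A+8\delta\sigma^2)(1+v_B+8\delta\sigma^2).\tag{10}$$
In the construction, $s$ is a uniform sign in $\{\pm1\}$.

**Case $t\ge1$.** Take $N=0$ and $Q_c=\mathbb E_s(1+s\Delta)\otimes(1+(-1)^cs\Gamma)$. By (6), $\operatorname{cost}(Q_c)^2\le(1+v_A)(1+v_B)$. Moreover,
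$$K(1+v_A)\le1+v_A+2(K-1)t^2\le1+v_A+\delta\sigma^2,$$
and likewise for $v_B$. This proves (10).

**Case $t<1$.** Put $\alpha=\max(|\Delta|,t)$ and $\beta=\max(|\Gamma|,t)$. Take
$$\begin{aligned}
N&=1-\alpha\otimes\beta=\frac1{1-t^2}\,\mathbb E_s\big[(1-st)(1+s\alpha)\otimes(1+st)(1-s\beta)\big],\\
Q_c&=\alpha\otimes\beta+(-1)^c\Delta\otimes\Gamma=\mathbb E_s\big[(\alpha+s\Delta)\otimes(\beta+(-1)^cs\Gamma)\big].
\end{aligned}$$
All factors on the right are nonnegative. Define
$$n_A=\frac{(1-t\alpha)^2+(\alpha-t)^2}{1-t^2},\qquad q_A=\alpha^2+\Delta^2,$$
and define $n_B,q_B$ in the same way from $\beta,\Gamma$. By (6) and Cauchy–Schwarz,
$$\big(\operatorname{cost}(N)+K\operatorname{cost}(Q_c)\big)^2\le\big([n_A]_r+K[q_A]_r\big)\big([n_B]_r+K[q_B]_r\big).$$

We bound the first factor. Since $t\le\alpha\le1$, we have $\alpha-t\le\alpha(1-t)\le(\alpha+t)(1-t^2)$. Therefore
$$n_A=1-\alpha^2+\frac{2(\alpha-t)^2}{1-t^2}\le1-t^2+(\alpha^2-t^2),$$
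and so
$$[n_A]_r\le1-t^2+\mathbb E[\Delta^2;\ |\Delta|>t].\tag{11}$$

Next write $q_A=t^2(1+\phi)$. Then $0\le\phi\le2\Delta^2/t^2$, so $\mathbb E\phi\le2$. Pointwise,
$$t^2\psi(\phi)\le\begin{cases}\Delta^2&\text{if }|\Delta|\le t,\\2\Delta^2&\text{if }t<|\Delta|\le\Lambda t,\\\delta\Delta^2&\text{if }|\Delta|>\Lambda t.\end{cases}$$
By (7) and (9),
$$\begin{aligned}[q_A]_r&\le t^2+(1+\delta)\big(\mathbb E[\Delta^2;\ |\Delta|\le t]+3\delta\sigma^2\big)\\
&\le t^2+\mathbb E[\Delta^2;\ |\Delta|\le t]+7\delta\sigma^2.\end{aligned}\tag{12}$$
Finally, $(K-1)[q_A]_r\le3(K-1)t^2\le\delta\sigma^2$. Adding this to (11) and (12) bounds the first factor by $1+v_A+8\delta\sigma^2$. The second factor is symmetric, so (10) holds.

**Conclusion.** Since $\sigma^2\le2$ and $\delta\le1/42$, the right side of (10) is at most
$$(1+v_A)(1+v_B)+40\delta\sigma^2.$$
Put $\theta'=(1-\delta)\theta\ge1+40\delta$. By (8),
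$$[1+\theta\Delta^2]_r\,[1+\theta\Gamma^2]_r\ge(1+\theta'v_A)(1+\theta'v_B)\ge(1+v_A)(1+v_B)+40\delta\sigma^2.$$
This proves the lemma. ∎

### 4.3 Completing the proof

Let $g$ be connected, and use the uniform distribution over its XOR-blocks. Both marginals have full support.

Let $\phi:X\to\mathbb R$ have mean $\bar\phi$ and variance $v$ under $\pi_X$. Over the random block and the random bit $s$, the average $\phi_s$ has mean $\bar\phi$ and variance $v-\mathbb E\operatorname{Var}_{A_s}(\phi)$. By connectivity, the subtracted term is positive unless $\phi$ is constant. By compactness, there is $\lambda<1$ with $\operatorname{Var}(\phi_s)\le\lambda v$ for all $\phi$. Choose $\lambda$ so that this also holds on $Y$, and fix $\theta\in(1,2]$ with $\theta\lambda<1$.

Put $F=(\phi_0+\phi_1)/2$ and $\Delta=(\phi_0-\phi_1)/2$. Since $\operatorname{Var}(\phi_s)=\operatorname{Var}(F)+\mathbb E\Delta^2$,
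$$\mathbb E_{\rm block}[F^2+\theta\Delta^2]\le\bar\phi^2+\theta\lambda v.$$

We claim that, for $p$ close enough to 2 and all $\phi\ge0$, this gives
$$\mathbb E_{\rm block}[F^2+\theta\Delta^2]\le\|\phi\|_p^2.\tag{13}$$
Normalize $\bar\phi=1$, so that $\phi\le B:=1/\min_x\pi_X(x)$. Taylor's theorem for $u^p$ on $[0,B]$ gives $\mathbb E\phi^p\ge1+\frac12p(p-1)B^{p-2}v$. Bernoulli's inequality then gives $\|\phi\|_p^2\ge1+(p-1)B^{p-2}v$. The coefficient of $v$ tends to 1 as $p\to2$, which proves the claim.

Fix $p<2$ for which Lemma 7 applies and (13) holds on both $X$ and $Y$. Given $f,h$ as in Lemma 5, apply Lemma 7 to each block with
$$F=\frac{f_0+f_1}2,\quad\Delta=\frac{f_0-f_1}2,\quad H=\frac{h_0+h_1}2,\quad\Gamma=\frac{h_0-h_1}2.$$
Average the resulting splits over the block. By (4), this gives the identity in (3). By Cauchy–Schwarz and concavity,
$$\operatorname{cost}(N)+K\operatorname{cost}(Q_c)\le\sqrt{[\mathbb E_{\rm block}(F^2+\theta\Delta^2)]_r\,[\mathbb E_{\rm block}(H^2+\theta\Gamma^2)]_r}.$$
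Applying (13) at each $\omega\in\Omega$ bounds the first bracket by $(\mathbb E_\omega\|f(\cdot,\omega)\|_p^p)^{2/p}=\|f\|_p^2$. The second is likewise at most $\|h\|_p^2$. Lemmas 5 and 6 complete the proof of Theorem 4(b). ∎

## 5. The main theorem

**Lemma 8.** Let $g$ be $K$-lifting. Suppose $S\circ g^n$ is solved with error $\varepsilon$ by a distribution over deterministic protocols, each with at most $\ell$ leaves. Then some fractional partition solves $S$ with error $\varepsilon$ and satisfies
$$\mathbb E_zK^{|\mathbf D|}\le\sqrt\ell\ \text{ for all }z,\qquad\sum_{D,o}w_{D,o}(K/2)^{|D|}\le\sqrt\ell.\tag{14}$$

*Proof.* Fix one deterministic protocol. Apply (2) to the indicator functions of the two sides of each leaf rectangle $R$. Label the resulting conjunctions with the output of that leaf.

The leaves partition the inputs. So we obtain a fractional partition whose output at $z$ is distributed exactly as the protocol's output on $\mu_z$. With $\pi=\pi_X^n\times\pi_Y^n$,
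$$\mathbb E_zK^{|\mathbf D|}\le\sum_R\sqrt{\pi(R)}\le\sqrt\ell.$$
Now average the weights over the choice of protocol. The error is at most $\varepsilon$ because $\mu_z$ is supported on encodings of $z$. The second inequality in (14) is the average of the first over uniform $z$. ∎

**Proof of Theorem 1.** A protocol of cost $C$ has at most $2^C$ leaves. Jensen's inequality and (14) give
$$C\ge2\log K\cdot\operatorname{fp}_\varepsilon(S).$$
Apply Theorem 4, noting that $2\log(2^{b/2-1}-1)\ge b-3$ for $b\ge6$. For $b=8$ we have $K/2=7/2\ge2$, so (14) also gives $\operatorname{prt}_\varepsilon(S)\le2^{C/2}$. ∎

### Comparison with earlier measures

An input is *critical* if it has a unique solution. The measure $\operatorname{cbs}(S)$ is the minimum, over functions solving $S$, of the maximum block sensitivity at a critical input.

The measure $\operatorname{CAdv}(S)$ is the minimum of $\max_z\sum_i\tau_z(i)$ over nonnegative weights satisfying
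$$\sum_{i:z_i\ne z'_i}\min(\tau_z(i),\tau_{z'}(i))\ge1$$
whenever $z,z'$ have no common solution. Restricting this definition to critical inputs can only decrease it.

Comparisons of the following kind were proved for prt in [JK].

**Proposition 9.** Let $\varepsilon<1/2$.

(a) $\operatorname{fp}_\varepsilon(S)\ge(\frac12-\varepsilon)\operatorname{cbs}(S)$.

(b) $\operatorname{fp}_\varepsilon(S)\ge(1-2\varepsilon)\operatorname{CAdv}(S)$.

(c) A partial Boolean function $S$ has $\frac13$-approximate degree at most $12\operatorname{fp}_{1/4}(S)$.

*Proof.* Fix an optimal partition, and let $\tau_z(i)=\Pr_z[\mathbf D\text{ reads }i]$. Then $\sum_i\tau_z(i)=\mathbb E_z|\mathbf D|$. Let $z^B$ be $z$ with the block $B$ flipped. A term that reads no variable of $B$ has the same probability at $z$ and $z^B$. Hence the output distributions at $z$ and $z^B$ have total variation distance at most $\sum_{i\in B}\tau_z(i)$.

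(a) As in [HN, GP], let $\varphi(z)$ be a most likely feasible output at $z$. Let $z$ be critical and suppose $\varphi(z^B)\ne\varphi(z)$. The output $\varphi(z)$ has probability at least $1-\varepsilon$ at $z$. At $z^B$ it is either infeasible or no more likely than $\varphi(z^B)$, so it has probability at most $1/2$. Thus $\sum_{i\in B}\tau_z(i)\ge\frac12-\varepsilon$. Sum over disjoint sensitive blocks.

(b) If $z,z'$ have no common solution, their output distributions are at distance at least $1-2\varepsilon$. Split the coordinates where they differ into the set $B$ on which $\tau_z\le\tau_{z'}$ and the remaining set $B'$. Apply the triangle inequality through $z^B=(z')^{B'}$. This shows that the weights $\tau/(1-2\varepsilon)$ are feasible.

(c) Keep the terms with output 1 and width at most $12\operatorname{fp}_{1/4}(S)$. Their sum lies in $[0,1]$ everywhere. By Markov's inequality, its error is at most $\frac14+\frac1{12}$. ∎

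The gap can be very large. Forrelation [Aar, AA] has quantum query complexity $O(1)$. Its approximate degree is therefore $O(1)$, and so are CAdv and cbs by [ABK]. Uniform inputs are no-instances with high probability, and forrelated inputs are yes-instances with high probability. Each conjunction of width $k\le n^{1/4}$ has the same probability under the two distributions up to a factor $1\pm O(k^2/\sqrt n)$ [Aar]. Applying this to the terms with output "no" and width at most $12\operatorname{fp}_{1/4}$ gives $\operatorname{fp}_{1/4}=\Omega(n^{1/4})$.

## 6. Tseitin formulas

Let $G=(V,E)$ be connected, with vertex labels in $\{0,1\}$ of odd sum. An assignment $z\in\{0,1\}^E$ *violates* a vertex if the parity of its incident edges differs from its label. The search problem $S_G$ asks for a violated vertex.

Flipping a path changes the status of exactly its two endpoints. The possible sets of violated vertices are exactly the sets of odd size.

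Call $T\subseteq V$ *$\eta$-linked* if at least $\eta\min(|W\cap T|,|T\setminus W|)$ edges leave every set $W\subseteq V$.

**Lemma 10.** If $T$ is $\eta$-linked and $|T|\ge3$, then
$$\operatorname{fp}_\varepsilon(S_G)\ge\Big(\frac23-\varepsilon\Big)\frac{\eta(|T|-1)}4.$$

*Proof.* As in [GP], we compare one violation with three. Here we may choose the connecting path after seeing the conjunction, so we do not need many disjoint paths.

Fix an optimal partition. For an odd set $U$, let $\nu_U$ be uniform on the assignments violating exactly $U$, and write $\nu_U(D)=\mathbb E_{\nu_U}D$. Write $v\sim_Dv'$ if $v$ and $v'$ remain connected after deleting the edges read by $D$.

Choose distinct $v_1,v_2,v_3\in T$ uniformly. If $v_2\sim_Dv_3$, flipping a path that avoids $D$ shows that $\nu_{\{v_1,v_2,v_3\}}(D)=\nu_{\{v_1\}}(D)$. By symmetry of the three vertices,
$$\frac13\ge\mathbb E\sum_Dw_{D,v_1}\,\nu_{\{v_1,v_2,v_3\}}(D)\ge\mathbb E\sum_Dw_{D,v_1}\,\nu_{\{v_1\}}(D)\,\mathbf 1[v_2\sim_Dv_3].$$
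Draw $z\sim\nu_{\{v_1\}}$, and then draw $(\mathbf D,\mathbf o)$ from the partition at $z$. The last expression equals $\Pr[\mathbf o=v_1\text{ and }v_2\sim_{\mathbf D}v_3]$. Since $\Pr[\mathbf o=v_1]\ge1-\varepsilon$,
$$\Pr[v_2\not\sim_{\mathbf D}v_3]\ge\tfrac23-\varepsilon.$$

Now fix $D$, delete its edges, and choose a component containing the most vertices of $T$. Every other component contains at most half of $T$. By linkedness, these other components together contain at most $2|D|/\eta$ vertices of $T$. Given $v_1$ and $\mathbf D$, each of $v_2,v_3$ is uniform on $T\setminus\{v_1\}$. Hence
$$\Pr[v_2\not\sim_{\mathbf D}v_3]\le\frac{4\,\mathbb E|\mathbf D|}{\eta(|T|-1)}.$$
Combining the two bounds proves the lemma. ∎

**Proof of Theorem 2.** In an expander, $V$ is $\Omega(1)$-linked. Lemma 10 and Theorem 1 give the lower bound $\Omega(n)$. Evaluating every gadget gives the upper bound $O(n)$.

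Every graph has a set $T$ of size $\Omega(\operatorname{treewidth}(G))$ in which any two subsets of equal size are joined by that many vertex-disjoint paths [HW]. Such a set is 1-linked, which gives the general bound. ∎

**Proposition 11.** If $G$ has $n$ vertices and bounded degree, then $\operatorname{cbs}(S_G)=O(n/\log n)$.

*Proof.* Let $d\ge3$ bound the degree, and put $L=\lfloor\frac12\log_dn\rfloor$. Define a solving function as follows. Join violated vertices at distance at most $L$, and output a vertex from a resulting cluster of odd size.

Let $z$ violate only $v$. Let $B$ have at most $L$ edges, none with an endpoint within distance $L$ of $v$. Each connected component of $B$ creates an even number of violations, all in one cluster. So $\{v\}$ is the only odd cluster of $z^B$, and $B$ is not sensitive. There are therefore at most $|E|/L+O(d^{L+1})=O(n/\log n)$ disjoint sensitive blocks. ∎

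## 7. Monotone formulas: proof of Theorem 3

Paul, Tarjan and Celoni [PTC] constructed $n$-node DAGs of indegree at most 2 in which pebbling a target node $t$ requires $P=\Omega(n/\log n)$ pebbles. In this game, a pebble may be placed on a node whose predecessors are all pebbled, and may be removed at any time.

The associated pebbling formula has the clause $\neg z_t$ and, for each node $v$, the clause $\bigwedge_{u\in\operatorname{pred}(v)}z_u\to z_v$. Let $S$ be the problem of finding a falsified clause. Take $g=\mathrm{IP}_8$, so that $K=7$.

**The function.** We use the generation construction of [RM]. There is one input variable for each clause and each assignment $a$ of elements of $X$ to the nodes of that clause.

* A variable for the clause of $v$ enables this rule: derive $(v,a_v)$ from the pairs $(u,a_u)$ with $u\in\operatorname{pred}(v)$.
* A variable for $\neg z_t$ declares $(t,a_t)$ accepting.

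The function $\Phi$ equals 1 iff an accepting pair can be derived. It has $N=\Theta(n)$ variables. Evaluating it in topological order gives a monotone circuit of size $O(N)$.

**The reduction.** Given $x$, Alice sets exactly the variables whose assignments agree with $x$. This is a 1-input. Given $y$, Bob sets a variable iff the bits $g(a_u,y_u)$ satisfy its clause. On his input, every derivable pair $(v,a)$ has $g(a,y_v)=1$, while every accepting pair has $g(a,y_t)=0$. So his is a 0-input.

A variable set by Alice and not by Bob identifies a falsified clause. By the Karchmer–Wigderson correspondence [KW], a monotone formula for $\Phi$ with $\ell$ leaves gives a deterministic protocol for $S\circ g^n$ with at most $\ell$ leaves. Lemma 8 yields
$$1=\sum_Dw_DD,\qquad\sum_Dw_D(7/2)^{|D|}\le\sqrt\ell,\tag{15}$$
where every $D$ of positive weight forces some clause to be false.

**The lower bound.** We use the connection between pebbling and Nullstellensatz from [dRMNPRV]. Form a graph on the node sets of size less than $P$, joining $U$ to $U\cup\{v\}$ whenever $\operatorname{pred}(v)\subseteq U$. Let $\mathcal C$ be the component of $\emptyset$. A path from $\emptyset$ is a legal pebbling, so no member of $\mathcal C$ contains $t$.

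Write $z^U=\prod_{u\in U}z_u$. Define a linear functional on multilinear polynomials by $\mathcal L(z^U)=\mathbf 1[U\in\mathcal C]$. Then $\mathcal L(1)=1$, and $|\mathcal L(D)|\le2^{|D|}$ for every conjunction.

Suppose $D$ falsifies a clause and $|D|<P$. If the clause is $\neg z_t$, every monomial of $D$ contains $t$. If it is the clause of $v$, then $D$ is a signed sum of differences $z^U-z^{U\cup\{v\}}$ between adjacent sets. In both cases $\mathcal L(D)=0$. Applying $\mathcal L$ to (15) gives
$$1\le\sum_{|D|\ge P}w_D2^{|D|}\le(4/7)^P\sqrt\ell.$$
Thus $\ell\ge3^P=2^{\Omega(N/\log N)}$.

**Optimality.** The pebbling search problem of any $s$-node DAG of indegree 2 has a decision tree of depth $O(s/\log s)$ [DT, Cha]. Apply this tree to a monotone circuit of size $s$, with its output gate as the target. Set $z_v=0$ iff node $v$ evaluates to 1 on Alice's input and 0 on Bob's.

Each query costs two bits. By monotonicity, only the clauses of input variables can be falsified. This solves the monotone Karchmer–Wigderson game, so the function has monotone depth $O(s/\log s)$ and formula size $2^{O(s/\log s)}$. ∎

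## 8. Certificates and nonnegative rank

A *conical $d$-junta* is a nonnegative combination of conjunctions of width at most $d$.

**Corollary 12.** Let $g$ be $K$-lifting, with $K>1$.

(a) Let $F$ be a Boolean function. If $\ell$ monochromatic rectangles cover the 1-inputs of $F\circ g^n$, then every 1-input of $F$ has a certificate of size at most $\log\ell/\log K$.

(b) Let $F:\{0,1\}^n\to[0,1]$, and let the matrix $F\circ g^n$ have nonnegative rank $\rho$. For every $d$, there is a conical $d$-junta $J$ with $0\le F-J\le\sqrt\rho\,K^{-d-1}$.

(c) In (b), if also $K\ge2$ and $\deg F\le d$, then $F+\sqrt\rho\,(2/K)^{d+1}$ is a conical $d$-junta.

*Proof.* (a) If $F(z)=1$, some rectangle $R$ in the cover has $\mu_z(R)\ge1/\ell$. For this rectangle, the bound in (2) is at most 1. So some $D$ with $w_DD(z)>0$ has $K^{|D|}\le\ell$. Every $z'$ satisfying $D$ has $\mu_{z'}(R)>0$, and hence $F(z')=1$.

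(b) Write $F\circ g^n=\sum_{j\le\rho}f_j\otimes h_j$ with nonnegative factors. Cauchy–Schwarz and nonnegativity give
$$\sum_j\|f_j\|_2\|h_j\|_2\le\sqrt\rho\,\Big\|\sum_jf_j\otimes h_j\Big\|_2\le\sqrt\rho.$$
Summing (2) gives $F=\sum_Dw_DD$, with $\sum_Dw_DK^{|D|}D(z)\le\sqrt\rho$ for all $z$. Let $J$ consist of the terms of width at most $d$.

(c) Averaging over $z$ gives $\sum_{|D|>d}w_D\le\eta:=\sqrt\rho\,(2/K)^{d+1}$. Every conjunction has Fourier $\ell_1$-norm 1. Hence $F-J$ has Fourier $\ell_1$-norm at most $\eta$, and it has degree at most $d$. So $F-J+\eta$ is a nonnegative combination of functions $1\pm\chi_I$, where $\chi_I$ is a parity character with $|I|\le d$. Each of these is a conical $d$-junta. ∎

Part (a) gives, for all Boolean functions, the kind of constant-gadget lifting that [Pab] proves for one family. Parts (b) and (c) are constant-gadget counterparts of the nonnegative rank theorems in [GLMWZ, KMR]. Exponential lower bounds for semidefinite relaxations of CSPs were recently announced in [SDP]. We have not compared parameters with that work and claim no new bound for a particular relaxation.
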